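\documentclass[]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{assum}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\estim}[1]{\mathcal{E}_{\mathrm{#1}}}
\newcommand{\Fb}{F^{\mathrm b}}
\newcommand{\fb}{f^{\mathrm b}}

\begin{document}
\title{The permeability of dilute random arrays of spheres via an equilibrated stress \textit{a posteriori} error estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An \textit{a posteriori} error estimate resembling those used in defeaturing is applied to Stokes flow through a random array of fixed unit spheres in $\R^3$. Formal calculations by Brinkman, Childress, Howells and Hinch predict that, at small volume fraction $\phi$, the inverse permeability is
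\[
\tfrac92\,\phi\,\Big(1+\tfrac{3}{\sqrt2}\,\phi^{1/2}+\tfrac{135}{64}\,\phi\log\phi+O(\phi)\Big).
\]
To our knowledge, only the leading term had been justified. We prove the whole formula for Poisson centres, for the usual hard-core thinnings of a Poisson process, and for hard spheres in equilibrium. The spheres are treated as features and are filled in. On the filled space we build an explicit velocity and an exactly equilibrated stress, and we restore the no-slip condition one feature at a time. A Prager--Synge argument bounds the error in the dissipation by the square of an estimator, and the estimator is of order $\phi$.
\end{abstract}

\section{Introduction}
The permeability of a porous medium measures how much viscous fluid crosses it under a given pressure gradient. The basic model of a disordered medium is an array of fixed spheres with random centres. If the spheres have unit radius and occupy a small volume fraction $\phi$, Stokes' drag law suggests that the inverse permeability is close to $9\phi/2$. Corrections cannot be found by adding up the contributions of pairs and triples of spheres, because the disturbance due to one sphere decays like $|x|^{-1}$ and the resulting integrals diverge. Brinkman \cite{Brinkman} proposed that the array screens this disturbance at a distance of order $\phi^{-1/2}$, and obtained a relative correction of order $\phi^{1/2}$. Childress \cite{Childress}, Howells \cite{Howells} and Hinch \cite{Hinch} went further, by resumming divergent series or truncating hierarchies of averaged equations. For the permeability tensor $\K$ they arrived at
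\begin{equation}\label{eq:main}
\K^{-1}=\frac{9\phi}{2}\Big(1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi\Big)\Id+O(\phi^2).
\end{equation}
Further terms are computed in \cite{KimRussel}. Disorder is essential here: for periodic arrays the first correction is of relative order $\phi^{1/3}$ \cite{Hasimoto}.

The rigorous theory is less precise. Darcy's law for stationary random media was derived in \cite{BeliaevKozlov}. Variational bounds on $\K$ were obtained in \cite{WeissbergPrager,Doi,RubinsteinTorquato}, and the upper bounds have the correct leading term. That term has also been identified in homogenization limits with vanishing volume fraction: see \cite{Allaire} for periodic media, and \cite{Rubinstein,GiuntiHoefer,Giunti} for random ones. Convergence rates and Gaussian fluctuations in the Brinkman limit were established in \cite{HoeferJansen}, following the scalar analysis of \cite{FOT}. Dilute expansions of high order are available for the effective viscosity of freely moving particles \cite{DuerinckxGloria}, but such particles exert no net force on the fluid and there is no screening length. We are not aware of a proof of either correction in \eqref{eq:main}.

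Our approach has a counterpart in a different subject. Defeaturing replaces a domain having many small holes by the filled domain, and asks for a computable bound on the resulting error \cite{BCV,BCGVV}. Buffa, Grappein and V\'azquez \cite{BGV} give such a bound for Poisson's equation with Neumann holes. They reconstruct an equilibrated flux without fitting the holes and use it in a Prager--Synge argument \cite{PragerSynge}. The error is then controlled by a flux mismatch, by equilibration defects, and by a sum of squares with one local term per neglected hole. An extension operator makes the constants independent of the number of holes. The problem on the perforated domain is never solved.

In this work we prove \eqref{eq:main} by a Prager--Synge argument, which we state in the same \emph{a posteriori} language. There are three main differences. First, the holes carry a no-slip condition, so the filled problem must retain their mean drag and is a Brinkman system. Second, the finite element solution is replaced by an explicit random field, namely the first two terms of the screened multiple scattering series of \cite{Childress,Hinch}. We write these as Wiener--It\^o integrals, a device used for other random media in \cite{ChristovMarkov}. Third, the spheres are not separated, so the features are clusters of spheres and the estimator is evaluated in the mean. Since the error in the dissipation is quadratic in the estimator, a field with relative error $O(\phi^{1/2})$ determines $\K$ with relative error $O(\phi)$. We never need the scattering series to converge.

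Section \ref{sec:model} describes the random media and defines $\K$. The approximate velocity and the equilibrated stress are built in Section \ref{sec:flux}. Section \ref{sec:apost} contains the \emph{a posteriori} bound, and Section \ref{sec:exp} deduces \eqref{eq:main} from it (Theorem \ref{thm:main}). Two technical lemmas are proved in the appendices.

\section{Notation and model problem}\label{sec:model}
We write $B_r(y)$ for an open ball of $\R^3$, $B_r=B_r(0)$ and $\hat x=x/|x|$. The uniform probability measure on $\partial B_1$ is denoted by $\mu$, and its translate by $y$ is denoted by $\mu_y$. The divergence of a matrix field is taken row by row. Throughout, $\lambda>0$ is smaller than a suitable absolute constant, and the constants in $\lesssim$ and $O(\cdot)$ are absolute.

All our media are built from one marked Poisson process. A mark $\kappa=(s,l)\in\R\times(0,\infty)$ stands for the time interval $[s,s+l]$, and $\nu(d\kappa)=\exp(-l)\,ds\,dl$. Let $N$ be the Poisson process of points $X=(y,\kappa)$, $y\in\R^3$, with intensity measure $dX=\lambda\,dy\,\nu(d\kappa)$. We call $X$ \emph{present} if its interval contains $0$, and then $a(X)=-s$ is its \emph{age}. The present marks have $\nu$-measure one, and their age is exponentially distributed with mean one. Hence the positions of the present points form a Poisson process $\eta$ of intensity $\lambda$.

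For a present point $X=(y,\kappa)$, let $Z(X)$ be the set of points $(y',\kappa')$ such that $|y'-y|\le2$ and the interval $\kappa'$ meets $[-a(X),0]$. Then
\begin{equation}\label{eq:zone}
\int_{Z(X)}dX'=\lambda|B_2|\,(1+a(X)).
\end{equation}
We say that $X$ is \emph{blocked} if another point of $N$ lies in $Z(X)$. Let $\eta_-\subset\eta$ be the set of positions of the present points that are not blocked.

\begin{assum}[Admissible media]\label{assum}
The set $\xi$ of sphere centres is a measurable, translation covariant function of $N$, and $\eta_-\subset\xi\subset\eta$.
\end{assum}

\begin{rem}\label{rem:examples}
Assumption \ref{assum} covers the following models.
\begin{enumerate}
\item Independent, possibly overlapping spheres: $\xi=\eta$.
\item Every covariant thinning of $\eta$ that keeps the points having no neighbour within distance $2$. This includes the Mat\'ern hard-core processes and random sequential adsorption, with the ages giving the order of arrival.
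\item The hard-sphere Gibbs process with activity $\lambda$. Indeed, regard each point of $N$ as an attempt to insert a sphere during its time interval, and accept it if and only if it overlaps no accepted sphere existing at its birth time. For small $\lambda$ this rule has a unique solution almost surely, and the accepted spheres existing at time $0$ have the Gibbs distribution \cite{FFG}. A present point that is not blocked is always accepted.
\end{enumerate}
\end{rem}

Let $\phi$ be $4\pi/3$ times the intensity of $\xi$. By \eqref{eq:zone}, a present point is blocked with probability $O(\lambda)$, so that
\begin{equation}\label{eq:phi}
\phi=\tfrac{4\pi}{3}\lambda\,(1+O(\lambda)).
\end{equation}
For non-overlapping spheres $\phi$ is the volume fraction. For $\xi=\eta$ the volume fraction is $1-\exp(-\phi)$, and either quantity may be used in \eqref{eq:main}.

A jointly measurable field $w(x)=w(x;N)$ is \emph{stationary} if $w(x+h;N+h)=w(x;N)$ for all $h\in\R^3$. For such fields we set $\E w=\E[w(0)]$, $(w,w')=\E[w(0)\cdot w'(0)]$ and $\|w\|^2=(w,w)$. Norms with a subscript, such as $\|\cdot\|_{L^2}$, refer to the space variable. Let $\mathcal H$ be the space of stationary vector fields that are almost surely in $H^1_{\rm loc}(\R^3)$ and satisfy $\|w\|+\|\nabla w\|<\infty$, and let
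\[
\mathcal V(\xi)=\{w\in\mathcal H:\ \dive w=0,\ \ w=0\text{ in }B_1(y)\ \ \forall y\in\xi\}.
\]

The model problem is the Stokes system driven by a constant force $f\in\R^3$:
\[
\begin{cases}
-\Delta w+\nabla q=f,\quad \dive w=0&\text{outside the balls } B_1(y),\ y\in\xi,\\
w=0&\text{in these balls}.
\end{cases}
\]
The permeability is the symmetric matrix with $\E w=\K f$. As usual (see \cite{BeliaevKozlov,RubinsteinTorquato}), it is defined through the variational form of the problem,
\[
f\cdot\K f=\sup_{w\in\mathcal V(\xi)}\big(2f\cdot\E w-\|\nabla w\|^2\big).
\]
Taking conditional expectations shows that the supremum is unchanged if $w$ is required to depend on $\xi$ only. Its finiteness will follow from our bounds. We fix a unit vector $e$ and study
\begin{equation}\label{eq:res}
\mathcal R(\xi):=(e\cdot\K e)^{-1}=\inf\{\|\nabla w\|^2:\ w\in\mathcal V(\xi),\ e\cdot\E w=1\}.
\end{equation}

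We finally recall some facts about Poisson processes \cite{LastPenrose,Last}. Set $D_X\Phi(N)=\Phi(N+\delta_X)-\Phi(N)$, and write $D_y$ for functionals of $\eta$. The Mecke formula, for nonnegative or integrable $\Phi$, and the Poincar\'e inequality, for square integrable $\Phi$, read
\begin{equation}\label{eq:mecke}
\E\sum_{X\in N}\Phi(X,N-\delta_X)=\int\E\,\Phi(X,N)\,dX,\qquad
\Var\Phi\le\int\E|D_X\Phi|^2\,dX.
\end{equation}
For $g\in L^2((\R^3)^n)$, not necessarily symmetric, let $I_n(g)$ be its Wiener--It\^o integral with respect to $\eta$. These integrals are centred for $n\ge1$, integrals of different orders are orthogonal, and
\begin{equation}\label{eq:iso}
\E|I_n(g)|^2\le n!\,\lambda^n\|g\|_{L^2}^2,\qquad \E[I_1(g)I_1(g')]=\lambda\int gg'.
\end{equation}
The difference $D_yI_n(g)$ is the sum of the $n$ integrals of order $n-1$ obtained by freezing one argument of $g$ at $y$. If $g(y,\cdot)$ vanishes for $y$ outside a bounded set and $\Phi(y;\eta)=I_{n-1}(g(y,\cdot))$, then
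\begin{equation}\label{eq:pathwise}
I_n(g)=\sum_{y\in\eta}\Phi(y;\eta-\delta_y)-\lambda\int\Phi(y;\eta)\,dy.
\end{equation}
Statements about added points hold for almost every position of these points, which is all that \eqref{eq:mecke} requires. By stationarity, one of them may be placed at the origin.

\section{Equilibrated stress reconstruction}\label{sec:flux}
We now fill in the spheres and keep only their mean drag. Define the inverse screening length $\alpha>0$ and the drag coefficient $t$ by
\begin{equation}\label{eq:alpha}
t=6\pi(1+\alpha),\qquad \alpha^2=\lambda t.
\end{equation}
Then $\alpha=\sqrt{6\pi\lambda}+O(\lambda)$. Let $G$ be the Green tensor of the Brinkman system, with Fourier transform $(\Id-\hat k\otimes\hat k)/(|k|^2+\alpha^2)$, and let $Y_0(x)=(4\pi|x|)^{-1}$. We set
\[
U=t\,\mu*G,\qquad M=\mu*U,\qquad T=\mu*\nabla Y_0=-\frac{x}{4\pi|x|^3}\,\mathbf 1_{\{|x|>1\}}.
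\]
The kernels $U$ and $M$ are even and take values in the symmetric matrices, and $T\in L^2$. For every $b\in\R^3$,
\begin{equation}\label{eq:kernelPDE}
(-\Delta+\alpha^2)(Ub)-t\nabla(T\cdot b)=t\,b\mu,\qquad \dive(Ub)=0,\qquad -\dive(b\otimes T)=b\mu .
\end{equation}

We compare the kernels with $m(x)=(1+|x|)^{-1}(1+\alpha|x|)^{-2}$. Direct integration gives
\begin{equation}\label{eq:m}
\|m\|_{L^2}^2\lesssim\alpha^{-1},\qquad \|m\|_{L^4}\lesssim1,\qquad \|m\|_{L^{6/5}}^2\lesssim\alpha^{-3}.
\end{equation}
Moreover $m\le1$, $m$ is radially decreasing, and $m(x/2)\le8m(x)$. Since one of $|y|$ and $|x-y|$ is at least $|x|/2$, it follows that
\begin{equation}\label{eq:mm}
m(x-y)\,m(y)\lesssim m(x),\qquad m^2*m^2\lesssim\alpha^{-1}m^2.
\end{equation}
The next lemma is proved in Appendix \ref{app:kernels}.

\begin{lemma}\label{lem:kernels}
We have $|U|+|M|\lesssim m$, $|\nabla U(x)|\lesssim(1+|x|)^{-2}$ and $\|U-\Id\|_{W^{1,\infty}(B_1)}\lesssim\alpha^2$. Furthermore,
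\begin{equation}\label{eq:Mfar}
M(x)=\frac{3}{4|x|}(\Id+\hat x\otimes\hat x)+O(\alpha+|x|^{-2})\qquad\text{for }4\le|x|\le\alpha^{-1}.
\end{equation}
\end{lemma}

Let $h\in L^2(\R^3)$ take values in the linear maps from $\R^3$ to scalars, vectors or matrices. For $n=1,2,3$ we define the stationary field
\[
S_n[h](x)=(-1)^{n-1}I_n\big(h(x-y_1)M(y_1-y_2)\cdots M(y_{n-1}-y_n)e\big),
\]
where $y_1,\dots,y_n$ are the integration variables. Since $\lambda\|M\|_{L^2}^2\lesssim\alpha$, \eqref{eq:iso} gives
\begin{equation}\label{eq:Sn}
\|S_n[h]\|^2\lesssim\lambda\alpha^{n-1}\|h\|_{L^2}^2 .
\end{equation}
The \emph{defeatured velocity} $u$ and its spherical mean $c=\mu*u$ are
\[
u=e+u_1+u_2,\quad u_n=-S_n[U],\qquad\qquad c=c_0+c_1+c_2,\quad c_0=e,\quad c_n=-S_n[M].
\]
Then $u\in\mathcal H$, $\dive u=0$, $\E u=e$, and for $n=1,2$
\begin{equation}\label{eq:un}
\|u_n\|^2+\|c_n\|^2\lesssim\alpha^n,\qquad\|\nabla u_n\|^2\lesssim\lambda\alpha^{n-1}.
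\end{equation}

We need to know how these fields react to additional spheres. The third bound below says that $u$ nearly satisfies the no-slip condition on a typical sphere.

\begin{lemma}\label{lem:palm}
Let $\eta'=\eta+\delta_{y_1}+\dots+\delta_{y_n}$ with $n\ge0$. Then
\begin{align}
\E\big[|u(x;\eta')|^2+|\nabla u(x;\eta')|^2+|c(x;\eta')|^2\big]&\lesssim(1+n)^4,\label{eq:palm1}\\
\E|D_yc(x;\eta')|^2&\lesssim(1+n)^2\,m(x-y)^2,\label{eq:palm2}\\
\E\|u(\cdot\,;\eta+\delta_0)\|_{H^1(B_1)}^2&\lesssim\lambda.\label{eq:palm3}
\end{align}
\end{lemma}
\begin{proof}
The third differences of $u$ vanish, and
\begin{align*}
D_yu(x)&=-U(x-y)\big(e+c_1(y)\big)+I_1\big(U(x-\cdot)M(\cdot-y)e\big),\\
D_{y'}D_yu(x)&=U(x-y)M(y-y')e+U(x-y')M(y'-y)e.
\end{align*}
The same formulas hold for $\nabla u$ and $c$, with $\nabla U$ and $M$ in place of $U$. In the identity
\[
u(x;\eta')=u(x)+\sum_jD_{y_j}u(x)+\sum_{i<j}D_{y_i}D_{y_j}u(x),
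\]
and in its analogues for $\nabla u$ and $c$, every term has second moment $O(1)$. This proves \eqref{eq:palm1}. By \eqref{eq:mm},
\[
\E|D_yc(x)|^2\lesssim m(x-y)^2+\lambda(m^2*m^2)(x-y)\lesssim m(x-y)^2,\qquad|D_{y'}D_yc(x)|\lesssim m(x-y),
\]
which proves \eqref{eq:palm2}. Finally, we regroup $u+D_0u$ as
\begin{equation}\label{eq:mismatch}
u(x;\eta+\delta_0)=(\Id-U(x))\big(e+c_1(0)\big)+\big(u_1(x)-c_1(0)\big)+u_2(x)+I_1\big(U(x-\cdot)M(\cdot)e\big),
\end{equation}
and bound the mean square of the $H^1(B_1)$ norm of each term. The first gives $O(\alpha^4)$ by Lemma \ref{lem:kernels}. As $c_1(0)$ is the mean of $u_1$ on $\partial B_1$, the second is controlled by $\|\nabla u_1\|^2\lesssim\lambda$. The third gives $O(\alpha^2)$ by \eqref{eq:un}. The fourth gives $O(\lambda)$ by \eqref{eq:iso}, because $m\in L^4$ and $\nabla U\in L^2$ with bounded norms.
\end{proof}

The stress will be in equilibrium with forces carried by the spheres. Define the random vector measures
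\[
F_n=\sum_{y\in\eta}c_n(y;\eta-\delta_y)\,\mu_y,\qquad F=F_0+F_1+F_2 .
\]
By \eqref{eq:palm1} and two applications of the Mecke formula, the sum of $|c(y;\eta-\delta_y)|$ over the points of $\eta$ in a bounded set has a finite second moment. Fix $\chi\in C_c^\infty(\R^3)$ with $\int\chi=1$. For $w\in\mathcal H$, the trace theorem then allows us to define
\[
\langle F,w\rangle=\E\int\chi\,w\cdot dF.
\]

Let $P=\nabla Y_0-\mu*\mu*\nabla Y_0$. This field is odd and integrable, it vanishes outside $\overline{B_2}$ by Newton's theorem, and $-\dive P=\delta_0-\mu*\mu$. The \emph{reconstructed stress} is
\[
\tau=\nabla u+\rho_1+\rho_2,\qquad \rho_1=-t\,S_3[\,b\mapsto b\otimes T\,],\qquad\rho_2(x)=\alpha^2\int u(x-y)\otimes P(y)\,dy .
\]

\begin{lemma}\label{lem:equil}
For every $w\in\mathcal H$ with $\dive w=0$,
\begin{equation}\label{eq:equil}
(\tau,\nabla w)=\alpha^2\,e\cdot\E w-t\langle F,w\rangle .
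\end{equation}
Moreover $\|\rho_1\|\lesssim\lambda$, $(\rho_1,\nabla u)=0$ and $\|\rho_2\|\lesssim\lambda^{3/2}$.
\end{lemma}
\begin{proof}
Set $p_n=t\,S_n[\,b\mapsto T\cdot b\,]$ for $n=1,2$. We claim that almost surely, in the sense of distributions,
\begin{align*}
(-\Delta+\alpha^2)u_n+\nabla p_n&=-tF_{n-1}+\alpha^2\mu*c_{n-1},\qquad n=1,2,\\
-\dive\rho_1&=-tF_2+\alpha^2\mu*c_2,\\
-\dive\rho_2&=\alpha^2(u-\mu*c).
\end{align*}
To obtain the first two lines, pair the left-hand side with a test field $\psi\in C_c^\infty$. The pairing commutes with the Wiener--It\^o integral, which is a bounded linear map on $L^2$. By \eqref{eq:kernelPDE}, the first factor of the kernel becomes $b\mapsto-t\,(\mu*\psi)(y_1)\cdot b$, which has compact support. We conclude by \eqref{eq:pathwise} and $\lambda t=\alpha^2$. The third line follows from the equation for $P$. Adding all the identities gives
\[
-\dive\big(\tau-(p_1+p_2)\Id\big)=\alpha^2e-tF.
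\]
The stress is locally square integrable and $F$ is locally a finite sum of surface measures, so we may test with $\chi w$. We then take expectations. The terms containing $\nabla\chi$ vanish by stationarity, since $\int\nabla\chi=0$, and the pressure drops out since $\dive w=0$. This is \eqref{eq:equil}.

By \eqref{eq:Sn}, $\|\rho_1\|^2\lesssim\lambda\alpha^2\lesssim\lambda^2$. The field $\rho_1$ is an integral of order three, hence orthogonal to $\nabla u$. Since $\int P=0$, we may replace $u(x-y)$ by $u(x-y)-u(x)$ in $\rho_2$. Therefore $\|\rho_2\|\lesssim\alpha^2\|\nabla u\|\lesssim\lambda^{3/2}$.
\end{proof}

\section{\emph{A posteriori} error analysis}\label{sec:apost}
The pair $(u,\tau)$ fails to solve the model problem for three reasons. The velocity does not vanish in the spheres, $\tau$ differs from $\nabla u$, and some forces act on spheres that may not belong to $\xi$. Each defect gives one component of the estimator.

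We call \emph{feature} a connected component of $\bigcup_{y\in\eta}B_2(y)$, and we write $C$ for its set of centres. We correct $u$ separately in each feature.

\begin{lemma}\label{lem:lift}
There is $z\in\mathcal H$ such that $\dive z=0$, $\E z=0$, $z=u$ in $B_1(y)$ for all $y\in\eta$, and $\|\nabla z\|\lesssim\lambda$.
\end{lemma}
\begin{proof}
Let $C_0$ be the feature containing the origin in the configuration $\eta+\delta_0$. Two centres are linked when their distance is less than $4$. By Cayley's formula, the tuples $(y_1,\dots,y_{n-1})$ for which $\{0,y_1,\dots,y_{n-1}\}$ is connected have measure at most $n^{n-2}|B_4|^{n-1}$. The Mecke formula therefore gives, for $\Phi\ge0$ and an absolute constant $L$,
\begin{equation}\label{eq:tree}
\E\big[\mathbf 1_{\{|C_0|\ge n\}}\Phi(\eta+\delta_0)\big]\le(L\lambda)^{n-1}\operatorname*{ess\,sup}_{y_1,\dots,y_{n-1}}\E\,\Phi\Big(\eta+\delta_0+\sum_j\delta_{y_j}\Big).
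\end{equation}
In particular, all features are bounded almost surely.

There is a bounded linear operator extending divergence-free fields in $H^1(B_1)$ to divergence-free fields in $H^1_0(B_2)$. It is obtained by taking any bounded extension and correcting its divergence, which has mean zero, with the Bogovski\u{\i} operator of the annulus \cite[Section III.3]{Galdi}. If $C=\{y\}$, let $z_C$ be this extension of $u|_{B_1(y)}$, so that
\begin{equation}\label{eq:single}
\|z_C\|_{H^1}^2\lesssim\|u\|_{H^1(B_1(y))}^2.
\end{equation}

If $|C|=n\ge2$, let $y_C$ be the lexicographically first centre and let $r=4n$. The feature lies in $B=B_r(y_C)$. The rescaled extension operator turns $u|_B$ into a compactly supported divergence-free field $\tilde u$ with $\|\tilde u\|_{H^1}\lesssim r\|u\|_{H^1(B)}$. The potential $A=\curl(Y_0*\tilde u)$ satisfies $\curl A=\tilde u$ and $\|\nabla A\|_{H^1}\lesssim\|\tilde u\|_{H^1}$. By the H\"older and Sobolev inequalities, $\|A\|_{L^2(B)}\lesssim r\|\nabla A\|_{L^2}$. Let $\chi_C$ be the convolution of the indicator function of $\bigcup_{y\in C}B_{3/2}(y)$ with a fixed mollifier supported in $B_{1/4}$, and set $z_C=\curl(\chi_CA)$. The derivatives of $\chi_C$ up to order two are bounded independently of $C$. Hence, for every $y\in C$,
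\begin{equation}\label{eq:multi}
\|z_C\|_{H^1}^2\lesssim n^4\|u\|_{H^1(B_{8n}(y))}^2.
\end{equation}

In both cases $z_C$ is divergence free, vanishes outside its feature, and equals $u$ in the unit balls centred in $C$. Having compact support, it also has zero integral. The field $z=\sum_Cz_C$ is stationary. We share the contribution of each feature equally among its centres and use the Mecke formula. Since the features are disjoint, \eqref{eq:single} and \eqref{eq:palm3} for $n=1$, and \eqref{eq:multi}, \eqref{eq:tree} and \eqref{eq:palm1} for $n\ge2$, give
\[
\|z\|^2+\|\nabla z\|^2=\lambda\,\E\big[|C_0|^{-1}\|z_{C_0}\|_{H^1}^2\big]\lesssim\lambda\Big(\lambda+\sum_{n\ge2}n^{11}(L\lambda)^{n-1}\Big)\lesssim\lambda^2 .
\]
In the same way, $\E z=\lambda\,\E[|C_0|^{-1}\int z_{C_0}]=0$.
\end{proof}

Let $\Fb$ be the part of $F$ carried by the blocked spheres,
\[
\Fb=\sum_{y\in\eta\setminus\eta_-}c(y;\eta-\delta_y)\,\mu_y,
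\]
and let $\fb\in\R^3$ be its mean per unit volume. The construction is invariant in law under the rotations that fix $e$, so $\fb$ is parallel to $e$. The following lemma is proved in Appendix \ref{app:blocked}. It is not needed when $\xi=\eta$.

\begin{lemma}\label{lem:blocked}
For every $w\in\mathcal H$ we have $|\langle\Fb,w\rangle-\fb\cdot\E w|\lesssim\lambda\|\nabla w\|$.
\end{lemma}

Let $\estim{thin}$ be the smallest constant such that $t\,|\langle\Fb,w\rangle-\fb\cdot\E w|\le\estim{thin}\|\nabla w\|$ for all $w\in\mathcal H$. With $\rho=\rho_1+\rho_2$, the \emph{total estimator} is
\[
\mathcal E=\estim{def}+\estim{eq}+\estim{thin},\qquad\estim{def}=\|\nabla z\|,\qquad\estim{eq}=\|\rho\|.
\]
It does not depend on $\xi$ or on the solution of the model problem.

\begin{prop}\label{prop:apost}
Let $v=u-z$. Under Assumption \ref{assum},
\[
0\le\|\nabla v\|^2-\mathcal R(\xi)\le\mathcal E^2\lesssim\lambda^2.
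\]
\end{prop}
\begin{proof}
The last inequality follows from Lemmas \ref{lem:equil}, \ref{lem:lift} and \ref{lem:blocked}. The first holds because $v\in\mathcal V(\eta)\subset\mathcal V(\xi)$ and $\E v=e$.

Let $w\in\mathcal V(\xi)$ with $e\cdot\E w=1$, and set $d=w-v$. Then $e\cdot\E d=0$, and hence $\fb\cdot\E d=0$. Since $\eta_-\subset\xi$, the field $d$ vanishes in the unblocked balls, so $\langle F,d\rangle=\langle\Fb,d\rangle$. From $\nabla v=\tau-\nabla z-\rho$ and \eqref{eq:equil} we get
\[
|(\nabla v,\nabla d)|=\big|t\langle\Fb,d\rangle+(\nabla z,\nabla d)+(\rho,\nabla d)\big|\le\mathcal E\,\|\nabla d\|.
\]
Consequently
\begin{equation}\label{eq:hyper}
\|\nabla w\|^2=\|\nabla v\|^2+2(\nabla v,\nabla d)+\|\nabla d\|^2\ge\|\nabla v\|^2-\mathcal E^2+\big(\|\nabla d\|-\mathcal E\big)^2,
\end{equation}
and it remains to take the infimum over $w$.
\end{proof}

\begin{rem}
The estimator also controls the flow itself. By \eqref{eq:hyper}, every minimizing sequence $(w_k)$ for \eqref{eq:res} satisfies $\limsup_k\|\nabla(w_k-v)\|\le2\mathcal E$. Hence the exact velocity gradient, whose norm is of order $\phi^{1/2}$, differs from the explicit field $\nabla u$ by $O(\phi)$.
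\end{rem}

\section{The dilute expansion}\label{sec:exp}
It remains to compute the dissipation of $v$. The equilibrium identity reduces this to a single integral, in which the choice of the local corrections $z_C$ plays no role.

\begin{theorem}\label{thm:main}
There are absolute constants $\lambda_0,L_0>0$ with the following property. If $0<\lambda\le\lambda_0$ and $\xi$ satisfies Assumption \ref{assum}, then $\K$ is finite and positive definite, and
\[
\Big|\,\K^{-1}-\frac{9\phi}{2}\Big(1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi\Big)\Id\,\Big|\le L_0\,\phi^2 .
\]
In particular, this holds for all the models of Remark \ref{rem:examples}.
\end{theorem}
\begin{proof}
Since $v$ vanishes in all the balls and $\E v=e$, \eqref{eq:equil} gives $(\tau,\nabla v)=\alpha^2$. Therefore
\[
\|\nabla v\|^2=\alpha^2-\mathrm I-\mathrm{II},\qquad\mathrm I=(\rho,\nabla v),\qquad\mathrm{II}=(\nabla z,\nabla v).
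\]
By Lemmas \ref{lem:equil} and \ref{lem:lift}, and since $\|\nabla u\|\lesssim\lambda^{1/2}$,
\[
\mathrm I=(\rho_2,\nabla u)-(\rho,\nabla z)=O(\lambda^2).
\]
For the second term we apply \eqref{eq:equil} to $z$, which has mean zero and agrees with $u$ on the spheres:
\[
\mathrm{II}=(\tau,\nabla z)-(\nabla z+\rho,\nabla z)=-t\langle F,u\rangle+O(\lambda^2).
\]
By the Mecke formula and stationarity, $\langle F,u\rangle=\lambda\,\E[c(0;\eta)\cdot\bar u]$, where $\bar u$ is the mean of $u(\cdot\,;\eta+\delta_0)$ on $\partial B_1$. Together with Proposition \ref{prop:apost}, this gives
\begin{equation}\label{eq:Rformula}
\mathcal R(\xi)=\alpha^2\big(1+\E[c(0;\eta)\cdot\bar u]\big)+O(\lambda^2).
\end{equation}

Averaging \eqref{eq:mismatch} over the sphere yields
\[
\bar u=(\Id-M(0))\big(e+c_1(0)\big)+c_2(0)+I_1(M^2e).
\]
By Lemma \ref{lem:kernels}, $|\Id-M(0)|\lesssim\alpha^2$. Recall that $c(0)=e-I_1(Me)+c_2(0)$ and $\|c_2\|^2\lesssim\alpha^2$. By orthogonality and \eqref{eq:iso},
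\begin{equation}\label{eq:cubic}
\E[c(0;\eta)\cdot\bar u]=-\lambda\int e\cdot M(x)^3e\,dx+O(\lambda).
\end{equation}
Since $|M|\lesssim m$, the regions $|x|\le4$ and $|x|\ge\alpha^{-1}$ contribute $O(1)$ to the integral. Between them, \eqref{eq:Mfar} gives
\[
M(x)^3=\frac{27}{64|x|^3}(\Id+7\,\hat x\otimes\hat x)+O\big(\alpha|x|^{-2}+|x|^{-4}\big),
\]
and the remainder again integrates to $O(1)$. The angular mean of $1+7(e\cdot\hat x)^2$ is $10/3$. Hence
\[
\int e\cdot M^3e\,dx=4\pi\cdot\frac{27}{64}\cdot\frac{10}{3}\,\log\frac1\alpha+O(1)=-\frac{45\pi}{16}\log\phi+O(1).
\]
By \eqref{eq:phi}, the right-hand side of \eqref{eq:cubic} equals $\frac{135}{64}\phi\log\phi+O(\phi)$. By \eqref{eq:alpha} and \eqref{eq:phi},
\[
\alpha^2=6\pi\lambda(1+\alpha)=\frac{9\phi}{2}\Big(1+\frac3{\sqrt2}\phi^{1/2}+O(\phi)\Big).
\]
Substituting in \eqref{eq:Rformula}, we obtain
\[
(e\cdot\K e)^{-1}=\frac{9\phi}{2}\Big(1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi+O(\phi)\Big),
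\]
uniformly in the unit vector $e$. Taking for $e$ the eigenvectors of $\K$ completes the proof.
\end{proof}

\begin{rem}
The two corrections come from different length scales. The term $\phi^{1/2}$ is the extra drag on one sphere in the screened medium, and it is fixed by \eqref{eq:alpha}. The logarithm comes from the third reflection between two spheres whose distance lies between the radius and the screening length. Neither term depends on the arrangement of the spheres at distances of order one, which is why all the media of Assumption \ref{assum} share them.
\end{rem}

\section{Conclusions}
The expansion \eqref{eq:main} of Brinkman, Childress, Howells and Hinch holds for independent spheres, for their hard-core thinnings and for equilibrium hard spheres, with a remainder that is uniform over these models. Like the estimate of \cite{BGV}, the proof works on the filled space with an equilibrated stress and one local correction per feature. It uses no regularity theory in the perforated domain and no minimal distance between the spheres.

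We have not identified the coefficient of $\phi^2$ in \eqref{eq:main}. In the formal theory \cite{Childress,KimRussel} it involves the exact two-sphere problem and the pair statistics at short range. Reaching it by this method would require an estimator of size $o(\phi)$. Particles of other shapes and planar arrays are not treated here either.

\appendix
\section{Proof of Lemma \ref{lem:kernels}}\label{app:kernels}
Partial fractions in Fourier space give
\[
G(x)=\frac{\exp(-\alpha|x|)}{4\pi|x|}\Id+\alpha^{-2}\nabla^2\frac{1-\exp(-\alpha|x|)}{4\pi|x|}
=\frac{g_1(\alpha|x|)\,\Id+g_2(\alpha|x|)\,\hat x\otimes\hat x}{4\pi|x|},
\]
where
\[
g_1(r)=\frac{(1+r+r^2)\exp(-r)-1}{r^2},\qquad g_2(r)=\frac{3-(3+3r+r^2)\exp(-r)}{r^2}.
\]
These functions are entire, with $g_1(r)=\frac12-\frac23r+O(r^2)$ and $g_2(r)=\frac12+O(r^2)$ near $0$. They satisfy $|g_i(r)|+|rg_i'(r)|\lesssim(1+r)^{-2}$ for $r\ge0$. Let $G_0(x)=(\Id+\hat x\otimes\hat x)/(8\pi|x|)$ be the Oseen tensor. It follows that
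\begin{equation}\label{eq:Gbounds}
|G(x)|\lesssim|x|^{-1}(1+\alpha|x|)^{-2},\qquad|\nabla G(x)|\lesssim|x|^{-2},\qquad|G-G_0|\lesssim\alpha,
\end{equation}
and that
\begin{equation}\label{eq:Gnear}
\Big\|G-G_0+\frac{\alpha}{6\pi}\Id\Big\|_{W^{1,\infty}(B_3)}\lesssim\alpha^2 .
\end{equation}
Stokes' solution for a translating sphere, whose surface force is uniform, reads
\[
6\pi\,\mu*G_0(x)=\begin{cases}\Id&|x|\le1,\\[2pt]
\frac{3}{4|x|}(\Id+\hat x\otimes\hat x)+\frac1{4|x|^3}(\Id-3\,\hat x\otimes\hat x)&|x|\ge1.\end{cases}
\]
This function is Lipschitz continuous. The pointwise bounds on $U$ and $\nabla U$ now follow from \eqref{eq:Gnear} for $|x|<2$, and from \eqref{eq:Gbounds} for $|x|\ge2$. The bound on $M$ follows by averaging. In $B_1$, \eqref{eq:Gnear} gives $U=(1+\alpha)(1-\alpha)\Id+O(\alpha^2)$ in the $W^{1,\infty}$ norm. Finally, if $|x|\ge4$ and $|x'-x|\le2$, then $G(x')=G_0(x)+O(\alpha+|x|^{-2})$. Since $M=t\,\mu*\mu*G$ and $t=6\pi+O(\alpha)$, this proves \eqref{eq:Mfar}.\qed

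\section{Proof of Lemma \ref{lem:blocked}}\label{app:blocked}
For $\varepsilon>0$ let $Y_\varepsilon(x)=\exp(-\varepsilon|x|)/(4\pi|x|)$ and $\Psi=Y_\varepsilon*\Fb$. The function $\mu*Y_\varepsilon$ and its gradient are bounded and decay exponentially, so $\Psi\in\mathcal H$. We have $(-\Delta+\varepsilon^2)\Psi=\Fb$, $\varepsilon^2\E\Psi=\fb$ and $\E\nabla\Psi=0$. Testing with $\chi w$ gives
\[
|\langle\Fb,w\rangle-\fb\cdot\E w|=|(\nabla\Psi,\nabla w)+\varepsilon^2(\Psi-\E\Psi,w)|\le V_\varepsilon^{1/2}\big(\|\nabla w\|^2+\varepsilon^2\|w\|^2\big)^{1/2},
\]
where $V_\varepsilon=\Var\nabla\Psi(0)+\varepsilon^2\Var\Psi(0)$. It suffices to prove $V_\varepsilon\lesssim\lambda^2$ and let $\varepsilon\to0$. With $X_0=(0,\kappa_0)$, the Poincar\'e inequality and stationarity give
\begin{equation}\label{eq:V}
V_\varepsilon\le\lambda\int\E\big[\|\nabla Y_\varepsilon*D_{X_0}\Fb\|_{L^2}^2+\varepsilon^2\|Y_\varepsilon*D_{X_0}\Fb\|_{L^2}^2\big]\,\nu(d\kappa_0).
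\end{equation}
For a finite sum $\sum_yb_y\mu_y$ in place of $D_{X_0}\Fb$, the bracket equals $\sum_{y,y'}b_y\cdot b_{y'}\,(\mu*\mu*Y_\varepsilon)(y-y')$. It is therefore bounded by a constant times
\[
Q(b)=\sum_{y,y'}\frac{|b_y|\,|b_{y'}|}{1+|y-y'|},
\]
and this bound extends to infinite sums by Fatou's lemma.

For a present point $X$, let $\beta(X,N)=\mathbf 1_{\{N(Z(X))\ge1\}}$. Bounding the indicator by the number of points in $Z(X)$, we get from \eqref{eq:zone} and the Mecke formula that
\begin{equation}\label{eq:beta}
\E[\beta(X,N)\Phi(N)]\lesssim\lambda(1+a(X))\operatorname*{ess\,sup}_{X'}\E\,\Phi(N+\delta_{X'})\qquad\text{for }\Phi\ge0.
\end{equation}
Adding $X_0$ changes $\Fb$ in three ways: $X_0$ may carry a force, it may block other points, and it may change the forces on points already blocked. Accordingly, we split the amplitudes of $D_{X_0}\Fb$ as $b^{\rm I}+b^{\rm II}+b^{\rm III}$. By \eqref{eq:V} and the triangle inequality, it is enough to show that $\int\E\,Q(b)\,\nu(d\kappa_0)\lesssim\lambda$ for each of the three parts.

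The first part occurs only if $X_0$ is present. It consists of the single amplitude $b_0^{\rm I}=\beta(X_0,N)\,c(0;\eta)$. By \eqref{eq:beta} and \eqref{eq:palm1}, $\E\,Q(b^{\rm I})\lesssim\lambda(1+a(X_0))$, whose integral over the present marks is $O(\lambda)$.

The second part is carried by the present points $X=(y,\kappa)$ of $N$, and
\[
|b_y^{\rm II}|\le\mathbf 1_{\{X_0\in Z(X)\}}\,|c(y;N-\delta_X+\delta_{X_0})|,
\]
where $c$ is computed from the present points of the configuration shown. Only points with $|y|\le2$ contribute, so $Q(b^{\rm II})\le\eta(\overline{B_2})\sum_y|b_y^{\rm II}|^2$. By the Mecke formula and \eqref{eq:palm1},
\[
\E\,Q(b^{\rm II})\lesssim\int_{X\text{ present}}\mathbf 1_{\{X_0\in Z(X)\}}\,dX.
\]
For fixed $X$ with $|y|\le2$, the marks $\kappa_0$ with $X_0\in Z(X)$ have measure $1+a(X)$. The integral over $\kappa_0$ is therefore $O(\lambda)$.

The third part occurs only if $X_0$ is present, and
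\[
b_y^{\rm III}=\beta(X,N-\delta_X)\,D_0c(y;\eta-\delta_y).
\]
By the Mecke formula, \eqref{eq:beta} and \eqref{eq:palm2}, the diagonal terms of $Q(b^{\rm III})$ have expectation $O(\lambda^2\|m\|_{L^2}^2)$. For the other terms we apply the Mecke formula to the two points $X=(y,\kappa)$ and $X'=(y',\kappa')$. We discard the factor $\beta$ belonging to $X'$ and use $\beta(X,N+\delta_{X'})\le\beta(X,N)+\mathbf 1_{\{|y-y'|\le2\}}$. The Cauchy--Schwarz inequality, \eqref{eq:beta} and \eqref{eq:palm2} give
\begin{multline*}
\E\big[\beta(X,N+\delta_{X'})\,|D_0c(y;\eta+\delta_{y'})|\,|D_0c(y';\eta+\delta_y)|\big]\\
\lesssim\Big(\lambda^{1/2}(1+a(X))^{1/2}+\mathbf 1_{\{|y-y'|\le2\}}\Big)\,m(y)\,m(y').
\end{multline*}
We now integrate, using the Hardy--Littlewood--Sobolev inequality $\iint m(y)m(y')|y-y'|^{-1}\lesssim\|m\|_{L^{6/5}}^2$ \cite[Theorem 4.3]{LiebLoss}. By \eqref{eq:m},
\[
\E\,Q(b^{\rm III})\lesssim\lambda^{5/2}\|m\|_{L^{6/5}}^2+\lambda^2\|m\|_{L^2}^2\lesssim\lambda^{5/2}\alpha^{-3}+\lambda^2\alpha^{-1}\lesssim\lambda .
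\]
The present marks have measure one, so the proof is complete.\qed

\end{document}
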